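\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbZ}{{\mathbb Z}}
\DeclareMathOperator{\arsinh}{arsinh}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{other}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{thm}{Theorem}
\newtheorem{defn}{Definition}

\begin{document}
\title[Injective holomorphic curves in $\bbC\times E$]
{Injective holomorphic curves in the product of a line and an elliptic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which compact Riemann surfaces admit, after finitely many
points are removed, an injective holomorphic map to $\bbC\times E$,
where $E$ is an elliptic curve.
\end{abstract}

\maketitle

\section{Introduction.}
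A long-standing problem, going back to Forster \cite{ForPlo} and Bell
and Narasimhan \cite{BNaPro}, asks whether every open Riemann surface
embeds holomorphically in $\bbC^2$. Many surfaces are known to embed
\cite{FWoBor,FWoEmb,KPoEmb}, but the problem is open even for a compact
surface with one point removed.

The problem makes sense for any two-dimensional target that satisfies
the Oka principle \cite{GroOka}, in particular for the quotients of
$\bbC^2$ by discrete groups of translations. Ritter \cite{RitStr}
proved that every map from a circular domain to $\bbC\times\bbC^*$ is
homotopic to an embedding. L\'arusson and Ritter \cite{LRiPro} found
that punctures make the question much harder, and left it open for
punctured surfaces. Dividing by one more translation gives the Lie
group $\bbC\times E$, where $E=\bbC/\Lambda$ is an elliptic curve. Every
open Riemann surface immerses in $\bbC\times E$ by \cite{GNaImm}. A
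compact bordered surface embeds in $\bbC\times E$ precisely when it
embeds in $\bbC^2$ (Section~\ref{sec:ex}, Proposition~\ref{th:bord}).
So we ask: {\em which punctured Riemann surfaces map injectively to
$\bbC\times E$?}

\begin{thm}\label{th:class}
Let $X$ be a compact Riemann surface. There exist a finite set
$P\subset X$ and an injective holomorphic map $X-P\to\bbC\times E$ if and
only if one of the following holds:

(A) there is a non-constant holomorphic map $X\to E$;

(B) $X$ is a Galois branched cover of $\bbP^1$ whose group is a product
of two finite cyclic groups, possibly trivial.

If $P$ is one point and $X$ has positive genus then (A) is necessary.
\end{thm}

No properness or growth condition is imposed on the map.

\begin{cor}\label{th:cor}
A very general compact Riemann surface of genus at least three, with any
finite set removed, has no injective holomorphic map to any
$\bbC\times E$. Neither does any non-empty Zariski open subset of
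$\bbC^2$. In particular $\bbC\times E$ contains no Fatou--Bieberbach
domain.
\end{cor}

Indeed such a surface has a simple Jacobian and no automorphisms, and a
plane model of it can be translated to meet any given Zariski open set.

The main difficulty is that injective maps $(u,z)$ can be highly
transcendental. For example $z$ can be replaced by $z+\Phi(u)$ for any
entire function $\Phi$. We work modulo this freedom. Throughout,
$R=X-P$ with $P\neq\emptyset$, and $\theta$ is the pull-back by $z$ of
the standard $1$-form of $E$.

\begin{defn}
Let $u:R\to\bbC$ be non-constant. A holomorphic $1$-form on $R$
\emph{descends} if it equals $u^*\phi$ for a holomorphic $1$-form $\phi$
on $u(R)$.
\end{defn}
{\em Remark.} A form $\alpha$ descends precisely when $\alpha/du$ takes
equal values at any two non-critical points of a fibre of $u$. Hence a
locally uniform limit of forms that descend on larger and larger subsets
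of $R$ also descends.

\begin{thm}\label{th:str}
If $(u,z):R\to\bbC\times E$ is holomorphic and injective and $u$ is
non-constant, then there is a holomorphic $1$-form $\omega$ on the
compact surface $X$ such that $\theta-\omega$ descends.
\end{thm}

The proof compares the sheets of the curve in two ways. Sheets over
$\bbC$ are disjoint. In Section~\ref{sec:sheets} we deduce that, modulo
a form that descends, $\theta$ is bounded by a power of $\log\max|u|$.
Sheets over $E$ are also disjoint. In Section~\ref{sec:trans} we deduce
that when the remaining form is large, $u$ omits a value on a large
part of $R$, and that an omitted value forces the conclusion.
Section~\ref{sec:comp} completes both proofs. The tools are classical
function theory. The results do not decide the embedding problem for
$\bbC^2$ or for $\bbC\times\bbC^*$.

\section{Omitted values.}\label{sec:omit}
We use the theorems of Bloch and Schottky in the following forms. The
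first holds because $\bbC-\Lambda$ contains no large disk. The second is
the Schwarz lemma combined with the lower bound for the Poincar\'e
metric of $\bbC-\{0,1\}$ in \cite{HemPoi}.

\begin{other}[Bloch]\label{th:bloch}
If $f$ is holomorphic on a disk of radius $r$ and omits $\Lambda$, then
$|f'|\leq C/r$ at the centre, where $C$ depends only on $\Lambda$.
\end{other}

\begin{other}[Schottky]\label{th:schottky}
If $f$ is holomorphic on a disk of radius $r$ and omits $0$ and $1$, then
$|\nabla\arsinh\log|f||\leq C/r$ at the centre, where $C$ is absolute.
\end{other}

From now on $C$ and $c$ denote positive constants, which may change from
line to line and may depend on $R$, $E$ and the map $(u,z)$.

Choose disjoint closed coordinate disks $|t|\leq1$ around the points of
$P$ and put $\xi=-\log t$, so that each end of $R$ is a half-cylinder.
Let $\sigma=\Re\xi$ on the ends and $\sigma=0$ elsewhere, and put
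$R_s=\{\sigma\leq s\}$. Measure lengths, areas and $1$-forms in a smooth
conformal metric equal to $|d\xi|$ on the ends. Fix $\delta_0<1$ so
small that disks of radius at most $\delta_0$ are coordinate disks up to
bounded distortion. A holomorphic $1$-form on $R$ of size
$O(e^{\sigma/2})$ has at most simple poles on $X$, and we call it {\em
logarithmic}. It is holomorphic on $X$ if its size tends to $0$.

Let $s\geq10$. The {\em standard disk} of $R_s$ at an interior point $x$
with $\sigma(x)\geq1$ is the immersed disk
\[|\xi-\xi(x)|<r(x)=\tfrac12\min(\sigma(x),s-\sigma(x)).\]
When $\sigma(x)<1$ it is the disk of radius $r(x)=\delta_0$. A {\em
standard path} runs in to $R_0$ with $\Im\xi$ constant, crosses $R_0$
along a path of bounded length, and runs out with $\Im\xi$ constant. For
$0<d\leq2$ any two points of $R_{s-d}$ are joined by a standard path,
and along it
\begin{equation}\label{eq:path}
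\int\frac1r\leq C\log\frac sd.
\end{equation}

\begin{lemma}\label{th:three}
Let $f\neq0$ be holomorphic with $|f|\leq1$ on $R_s$, and let $e^{-q(x)}$
be the supremum of $|f|$ on the concentric half of the standard disk at
$x$. Then $q(x')\leq(s/d)^Cq(x)$ for $x,x'\in R_{s-d}$.
\end{lemma}
\begin{proof}
By the three circles theorem $q$ changes by a bounded factor when $x$
moves a distance $cr(x)$. Now use (\ref{eq:path}).
\end{proof}

Put $L(s)=\log\max_{R_s}|u|$.

\begin{cor}\label{th:count}
Let $s$ be large, $0<\delta\leq\delta_0$ and $Q=sL(s)/\delta$. On
$R_{s-\delta}$ the function $u$ has at most $Q^C$ critical points, takes
each value at most $Q^C$ times, and satisfies
\[\int_{R_{s-\delta}}\frac{|du|}{|u-w|}\,dA\leq Q^C\quad\mbox{for all }
w\in u(R_s).\]
\end{cor}
\begin{proof}
For $f=\frac12e^{-L(s)}(u-w)$ we have $q\leq L(s)+C$ at a fixed point of
$R_0$, uniformly in $w$. Hence $q\leq Q^C$ on $R_{s-\delta}$. This set is
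covered by $Q^C$ halves of standard disks, and the Poisson--Jensen
formula on each gives the last two claims. Taking $w=u(x)$ shows that
the maxima of $|du|$ on one half and on nine tenths of the standard disk
at $x$ have ratio at least $\exp(-Q^C)$. Jensen's formula then bounds the
number of critical points.
\end{proof}

The next lemma is a form of the Wiman--Valiron theorem (see
\cite{HayLoc}). We obtain it by maximising a weighted derivative, as in
Zalcman's rescaling argument \cite{ZalHeu}.

\begin{lemma}\label{th:window}
There is a constant $C_1\geq1$, depending only on $R$, such that for
each $B\geq30$ there is $k_0\geq3$ with the following property. Let
$k\geq k_0$, let $\alpha\neq0$ be a holomorphic $1$-form near $R_s$, and
let $x_0$ maximise $|\alpha|e^{-\sigma/2}(s-\sigma)^k$ on $R_s$. Put
\[s_0=\sigma(x_0),\quad d=s-s_0,\quad\nu=\frac12+\frac kd,\quad
N=\frac{|\alpha(x_0)|}{\nu},\]
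and suppose $s_0\geq10B$. Then:

(i) $\nu\geq9/10$, and hence $d\leq3k$ and $\nu\leq3k/d$.

(ii) There is a holomorphic map from the disk $|\eta|<B$ to $R_s$, called
the \emph{window}, along which $\alpha$ has the primitive $a=Ne^\eta$ and
\[|\nu(\sigma-s_0)-\Re\eta|\leq1/100.\]
Distinct values of $\eta$ whose imaginary parts differ by at most $\pi$
give distinct points of $R$.

(iii) Continue $a$ from a point of the window with $\Re\eta\leq-1$ along
a standard path in $R_{s_0}$, and over the standard disks of $R_{s_0}$ at
the points of this path. Then $|a|\leq C_1N$. Moreover $\alpha=o(N)$ on
each fixed compact set as $s_0\to\infty$.
\end{lemma}
\begin{proof}
Put $\eta'=\nu(\xi-\xi(x_0))$ and
$h=e^{-\eta'}(\alpha/d\xi)/|\alpha(x_0)|$. We have $\nu d\geq k$, and
$-\log(1-t)\leq t+t^2$ for $|t|\leq1/2$. So for large $k$ the choice of
$x_0$ gives
\[|h(0)|=1,\qquad|h|\leq\exp(|\eta'|^2/k)\quad\mbox{for }|\eta'|\leq4B.\]
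By the maximum principle $h-h(0)$ is uniformly small on $|\eta'|\leq3B$
when $k$ is large. Since $\alpha/d\xi$ has period $2\pi i$ in $\xi$, if
$1/2<\nu<9/10$ then $h(2\pi i\nu)=e^{-2\pi i\nu}h(0)$, a contradiction.
This proves (i). A suitable primitive of $\alpha$ is
$a=Nh(0)e^{\eta'}(1+o(1))$ as $k\to\infty$, and $\eta=\log(a/N)$ gives
(ii). Where $\sigma=s_0-y$ with $y\geq0$ we have
\[|\alpha|\leq\nu Ne^{-y/2}(1+y/d)^{-k}\leq\nu N(1+\nu y/3)^{-3},\]
and (iii) follows by integration.
\end{proof}

\section{Sheets over the line.}\label{sec:sheets}
From now on $(u,z):R\to\bbC\times E$ is injective and $u$ is non-constant.
In this section we average $\theta$ over the sheets of $u$. Since $u$
need not be proper, the average is only piecewise holomorphic and must
be corrected.

\begin{prop}\label{th:first}
With $s$, $\delta$ and $Q$ as in Corollary~\ref{th:count}, there is a
holomorphic $1$-form $\phi$ on a neighbourhood of $u(R_{s-3\delta})$ such
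that $|\theta-u^*\phi|\leq Q^C$ on $R_{s-4\delta}$.
\end{prop}
\begin{proof}
Let $Z$ be the set of points of $R_{s-\delta}$ lying over critical
values of $u|R_{s-\delta}$. It has at most $Q^C$ elements. For
$x\in R_{s-2\delta}$ let $\rho(x)$ be the supremum of the radii
$\epsilon\leq\delta/4$ with the following two properties: the disk
$D(x,\epsilon)$ misses $Z$, and every germ $y$ at $x$ with $u\circ y=u$
and $y(x)\in R_{s-2\delta}$ extends to a holomorphic map from
$D(x,\epsilon)$ to the interior of $R_{s-\delta}$. Put $\rho=0$ on $Z$.

If $y(x)\neq x$ then $y$ has no fixed point in this disk, so by
injectivity a lift of $z-z\circ y$ omits $\Lambda$.
Theorem~\ref{th:bloch} gives
\begin{equation}\label{eq:slope}
\left|\frac{\theta}{du}(x)-\frac{\theta}{du}(x')\right||du(x)|\leq
\frac C{\rho(x)}
\end{equation}
whenever $x,x'\in R_{s-2\delta}-Z$ and $u(x)=u(x')$. We need the following
estimate, whose proof we postpone.

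\begin{lemma}\label{th:rho}
$\int_{R_{s-2\delta}}\rho^{-1}dA\leq Q^C$.
\end{lemma}

By Fubini's theorem there is $s'$ between $s-3\delta$ and $s-2\delta$
such that $\Omega=\{\sigma<s'\}$ has boundary disjoint from $Z$ and
$\int_{\partial\Omega}\rho^{-1}\leq Q^C$. For $w\in u(\Omega)$ let
$\psi(w)$ be the mean of $\theta/du$ over $u^{-1}(w)\cap\Omega$. The trace
of a holomorphic form is holomorphic across critical values. So $\psi$ is
locally bounded on $u(\Omega)$, and holomorphic off $u(\partial\Omega)$,
which is a finite union of real analytic arcs.

Near a general point of such an arc in $u(\Omega)$, the means on the two
sides involve the same non-empty set of interior sheets. They differ only
through sheets that meet $\partial\Omega$. By (\ref{eq:slope}) the
integral of the absolute value of the jump of $\psi$ along all the arcs
is at most $C\int_{\partial\Omega}\rho^{-1}$. Hence
$\partial\psi/\partial\bar w$ is a measure $\mu$ on $u(\Omega)$ of total
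variation at most $Q^C$. Put
\[\psi_1(w)=\frac1\pi\int\frac{d\mu(w')}{w-w'},\qquad
\phi=(\psi-\psi_1)\,dw.\]
Then $\phi$ is holomorphic on $u(\Omega)$. By (\ref{eq:slope}),
Lemma~\ref{th:rho} and Corollary~\ref{th:count},
\[\int_\Omega|\theta-u^*\phi|\,dA\leq C\int_\Omega\frac{dA}\rho+
\|\mu\|\sup_{w'\in u(\Omega)}\int_\Omega\frac{|du|}{|u-w'|}\,dA\leq Q^C.\]
The mean value inequality on disks of radius $\delta$ completes the
proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{th:rho}]
It is enough to show that $\{\rho<\epsilon\}$ has area at most
$Q^C\epsilon^2$ for $\epsilon\leq\delta/4$. The $\epsilon$-neighbourhood of
$Z$ satisfies this bound, so consider a point $x$ outside it with
$\rho(x)<\epsilon$. Let $\Gamma$ be the curve $u(x_1)=u(x_2)$ in the square
of the interior of $R_{s-\delta}$. Both its projections have at most
$n\leq Q^C$ sheets.

By the monodromy theorem some germ $y$ tends to $\partial R_{s-\delta}$
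along a path in $D(x,\epsilon)$. So $\Gamma$ contains a path with
$x_1\in D(x,\epsilon)$ along which $\sigma(x_2)$ runs from $s-2\delta$ to
$s-\delta$. For any $m$ we can centre on this path $m$ disjoint bidisks of
radii $\epsilon$ and $\delta/4m$. Let $A_1$ and $A_2$ be the areas, with
multiplicity, of the two projections of the part of $\Gamma$ over
$D(x,2\epsilon)$. Lelong's inequality says that an analytic curve through
the centre of the unit ball has area at least $\pi$. Applied in each
rescaled bidisk it gives
\[\frac{A_1}{\epsilon^2}+\frac{m^2A_2}{\delta^2}\geq cm.\]
Since $A_1\leq Cn\epsilon^2$, taking $m$ to be a large constant multiple of
$n$ gives $A_2\geq c\delta^2/n$. The second projection of all of $\Gamma$
has area at most $Cns$. So a $4\epsilon$-separated set of such points $x$
has at most $Q^C$ elements, as required.
\end{proof}

\section{Transcendental curves.}\label{sec:trans}
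In this section $u$ is {\em transcendental}, meaning that it is not
meromorphic on $X$. Then $L(s)/s\to\infty$, and $u(R)$ is $\bbC$ or $\bbC$
minus a point. We apply Lemma~\ref{th:window} with one fixed large $B$,
and write $k_0$ for the corresponding exponent. The lower bounds required
of $B$ appear in the proofs and depend only on $C_1$ and $\Lambda$.

\subsection{Logarithmic sheets.}
When $u$ omits a value $b$ on $R_s$, a single sheet of $\log(u-b)$ near
the boundary can be compared with the whole inner part of the curve.

\begin{prop}\label{th:hole}
Suppose that along a sequence $s\to\infty$ there are values
$b=b(s)\notin u(R_s)$ with
\[\max_{R_s}\ \frac{|du|}{|u-b|}\min(1,s-\sigma)^{k_0}\to\infty.\]
Then $\theta-\omega$ descends for some holomorphic $1$-form $\omega$ on $X$.
\end{prop}
\begin{proof}
Take $\alpha=du/(u-b)$ and $k=k_0$ in Lemma~\ref{th:window}. Suppose $s_0$
is bounded along a subsequence. Then a further subsequence of
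$\alpha/|\alpha(x_0)|$ converges to a non-zero logarithmic form. This form
is a multiple of $du/(u-b_\infty)$ or of $du$, according as the limit
$b_\infty$ of $b$ is finite or infinite. Either way $u$ is meromorphic on
$X$, a contradiction. So $s_0\to\infty$ and the lemma applies. The
hypothesis gives $|\alpha(x_0)|e^{d/2}d^{k_0}\to\infty$, and part (i) then
gives $N\to\infty$.

For $B$ large the window contains a sheet mapped isomorphically by $a$
onto the disk with centre $10iC_1N$ and radius $5C_1N$. This sheet lies
outside $R_{s_0}$. On it $z$ lifts to a holomorphic function $h(a)$. Let
$J$ be the set of integers $j$ with $|2\pi j-10C_1N|\leq2C_1N$. Since
$u-b$ is a constant multiple of $e^a$, injectivity gives
\begin{equation}\label{eq:miss}
z(x)\neq h(a(x)+2\pi ij)\ \mbox{ in }E,\qquad j\in J.
\end{equation}
This holds for the branches of $a$ in Lemma~\ref{th:window}(iii). Since
$\alpha=o(N)$ on compact sets, it also holds on any fixed compact subset
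of the universal cover of $R$ once $s$ is large.

Fix $j\in J$ for each $s$ and put $\omega_s=\theta-h'(a+2\pi ij)\alpha$.
Theorem~\ref{th:bloch} on standard disks gives $|\omega_s|\leq C/r$. For an
integer $m\neq0$ the function $h(a+2\pi im)-h(a)$ omits $\Lambda$ where it
is defined. Theorem~\ref{th:bloch} on disks of radius $C_1N$ therefore
shows that $h'(a+2\pi ij)$ changes by $O(1/N)$ when we change the branch
of $a$, or pass to another point of the same fibre of $u$, within a fixed
compact set. There $\alpha=o(N)$. So a subsequence of $\omega_s$ converges
to a single-valued form $\omega$ on $R$ such that $\theta-\omega$ descends.
Finally $|\omega|\leq C/(1+\sigma)$, so $\omega$ is holomorphic on $X$.
\end{proof}

\subsection{Sheets over the elliptic curve.}
We next produce an omitted value from a large $1$-form.

\begin{prop}\label{th:second}
There is an exponent $C_0$ such that the following holds for every fixed
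$k\geq k_0$. Along a sequence $s\to\infty$ let $(u,z')$ be an injective
holomorphic map from a neighbourhood of $R_s$ to $\bbC\times E$, where
$z'$ may depend on $s$. Apply Lemma~\ref{th:window} to $\alpha=dz'$ and
put $T=s/\min(d,1)$. Suppose that $s_0\to\infty$, $N\to\infty$ and
\[L(s_0-1/\nu)\geq T^{C_0}.\]
Then for large $s$ the function $u$ omits a value $b$ on $R_{s_0-1/\nu}$,
and $|du|/|u-b|\geq T^{3k_0}$ at some point of $R_{s_0-3/(2\nu)}$.
\end{prop}
\begin{proof}
Use the local coordinate $\zeta=a/N=e^\eta$ on the window and write
$u=g(\zeta)$ there. Put $\epsilon=e^{-2B}$. Multiply a fixed basis of
$\Lambda$ by $\lfloor\epsilon N\rfloor/N$ to obtain vectors
$\lambda_1,\lambda_2$ of size comparable to $\epsilon$. Translation by a
short integer combination of them is well-defined on $|\eta|<B-1$ and
preserves $z'$. Hence the translates of $g$ by distinct such vectors take
distinct values at every point.

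{\em Step 1: the shape of $g$.} In this step and the next, constants are
independent of $B$. For any three distinct translates $g_1,g_2,g_3$ the
ratio $(g_2-g_1)/(g_3-g_1)$ omits $0$ and $1$. By
Theorem~\ref{th:schottky},
\begin{equation}\label{eq:ratio}
\arsinh\log\left|\frac{g_2-g_1}{g_3-g_1}\right|\quad
\mbox{varies by at most $C$ on }|\eta|\leq2B/3.
\end{equation}
Of the two differences $g(\zeta+\lambda_j)-g(\zeta)$, let
$G(\zeta)=g(\zeta+\lambda_i)-g(\zeta)$ be the larger at $\eta=0$. By
(\ref{eq:ratio}) the other is at most $C|G|$ throughout. So $|G|$ is
comparable to the diameter of the triangle with vertices
$g(\zeta),g(\zeta+\lambda_1),g(\zeta+\lambda_2)$. The function
$\chi=\log|G|$ is harmonic. Put
$\chi_j(\zeta)=\chi(\zeta+\lambda_j)-\chi(\zeta)$.

The triangles at $\zeta$ and at $\zeta+\lambda_j$ share the vertex
$g(\zeta+\lambda_j)$, and each has diameter comparable to its longer edge
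at that vertex. So up to a bounded error, $\chi_j$ is a maximum of minima
of logarithms of ratios as in (\ref{eq:ratio}). Hence $\arsinh\chi_j$
varies by at most $C$ on $|\eta|\leq3B/5$. Let $\kappa$ be the value of
$1+\max_j|\chi_j|$ at $\eta=0$ and put $\ell=\kappa/\epsilon$. Then
$|\chi_j|\leq C\kappa$. If $\kappa$ exceeds a certain constant then there
is $\lambda\in\{\pm\lambda_1,\pm\lambda_2\}$ with
\begin{equation}\label{eq:decay}
\chi(\zeta+\lambda)\leq\chi(\zeta)-c\kappa\quad\mbox{on }|\eta|\leq B/2.
\end{equation}
Otherwise put $\lambda=\lambda_1$.

Suppose a harmonic function changes by at most $M$ under translation by
$\lambda_1$ and $\lambda_2$ near a disk of radius $C\epsilon$, with $C$
large. Its oscillation on the disk is at most $O(M)$ plus its oscillation
on a central period parallelogram. By the gradient estimate the latter is
at most half the oscillation on the disk. So the gradient at the centre is
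$O(M/\epsilon)$. Applying this to $\chi$ and then to $g$ gives
\begin{equation}\label{eq:grad}
|\nabla\chi|\leq C\ell,\qquad|g'|\leq e^{\chi+C\ell}\quad
\mbox{on }|\eta|\leq B/2,
\end{equation}
with derivatives taken in $\zeta$.

{\em Step 2: the value $b$.} Put $v=\lambda/|\lambda|$. The half-annulus
\[S=\{|\Re\eta|\leq B/3,\ |\Im\eta-\arg v|<\pi/2\}\]
is embedded in $R$ with coordinate $\zeta$. Let $\mu$ and $\mu'$ be
positive integer multiples of $\lambda$ whose lengths are within $1$ of
$10C_1$ and of a much larger constant $A$ respectively. Take $B$ so large
that $e^{B/3}\geq2A$, and put $b=g(\mu')$.

Suppose (\ref{eq:decay}) holds with $c\kappa\geq1$, so that $\chi$ decreases
at rate at least $c\ell$ in the direction $v$. We claim that
\begin{equation}\label{eq:near}
|g(\zeta)-b|\leq Ce^{\chi(\zeta)}\quad\mbox{for }\zeta\in S,\
|\zeta|\leq20C_1.
\end{equation}
Move from $\zeta$ in steps of $\lambda$ to $\zeta+\mu'$. The increments of
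$g$ are bounded by a geometric series with sum $Ce^{\chi(\zeta)}$. By
(\ref{eq:grad}) the remaining difference $|g(\zeta+\mu')-b|$ is at most
$\exp(\chi(\zeta)-cA\ell+C\ell)$, with $C$ independent of $A$. This proves
the claim for $A$ large.

For $t=e^{-2}$ or $e^{-3}$, one of the points $tv$ and $tv+\lambda_i$ has
$|g-b|\geq\frac12e^{\chi(tv)}$. Call that point $\zeta_t$, so that
\begin{equation}\label{eq:far}
|g(\zeta_t)-b|\geq\exp(\chi(\zeta_t)-C\epsilon\ell).
\end{equation}
Move from $\zeta_{e^{-3}}$ in steps of $\lambda$ until $|\zeta|$ reaches
$e^{-2}$. For $B$ large, so that $\epsilon$ is small, (\ref{eq:decay}),
(\ref{eq:near}) and (\ref{eq:far}) show that $\log|g-b|$ drops by at least
$c\ell$ along this segment. The segment lies in $R_{s_0-3/(2\nu)}$ and has
bounded length in $R$. We now fix $B$, and allow constants to depend on it.

{\em Step 3: comparison with the inner part of the curve.} Let $x_*$ be
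the point $\zeta_*=\zeta_{e^{-2}}$ of the window. Continue $\zeta=a/N$ from
$x_*$ as in Lemma~\ref{th:window}(iii), so that $|\zeta|\leq C_1$. The
points $\zeta(x)+\mu$ and $\zeta(x)+\mu+\lambda_i$ of $S$ lie outside
$R_{s_0}$, and $z'$ has the same value at them as at $x$. By injectivity
\[V(x)=\frac{u(x)-g(\zeta(x)+\mu)}{G(\zeta(x)+\mu)}\]
omits $0$ and $1$. Theorem~\ref{th:schottky} and (\ref{eq:path}) give
\begin{equation}\label{eq:V}
\bigl|\arsinh\log|V(x)|-\arsinh\log|V(x_*)|\bigr|\leq C\log T,\qquad
x\in R_{s_0-1/\nu}.
\end{equation}
Here $C$ is independent of $k$, because $s\nu\leq3kT\leq T^2$ for large $s$.

By (\ref{eq:grad}) we have $\chi=\chi(\zeta_*)+O(\ell)$ on $S$ and
$\log|V(x_*)|\leq C\ell$. Fix $o\in R_0$. Then (\ref{eq:grad}) and
(\ref{eq:V}) give
\[|u-u(o)|\leq\exp(\chi(\zeta_*)+\ell T^C)\quad\mbox{on }R_{s_0-1/\nu}.\]
At one of $\zeta_*$ and $\zeta_*+\lambda_i$ we have
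$|u-u(o)|\geq\frac12e^{\chi(\zeta_*)}$. By Lemma~\ref{th:three} the supremum
of $|u-u(o)|$ on a fixed disk around $o$ is therefore at least
$\exp(\chi(\zeta_*)-\ell T^C)$. That supremum is a constant, so
$\chi(\zeta_*)\leq\ell T^C$ and hence
\[L(s_0-1/\nu)\leq\ell T^C.\]

Thus by the choice of $C_0$ we can make $\ell$ exceed any prescribed power
of $T$. In particular $\kappa\to\infty$ and the estimates of Step 2 apply.
They give $\log|V(x_*)|\geq c\ell$. By (\ref{eq:V}), $|V|$ tends to infinity
uniformly on $R_{s_0-1/\nu}$, and there (\ref{eq:near}) gives
\[|u-b|\geq|G(\zeta+\mu)|(|V|-C)>0.\]
Finally $|du|/|u-b|\geq c\ell\geq T^{3k_0}$ somewhere on the segment of
Step 2.
\end{proof}

{\em Remark.} We have $2\nu\leq T^2$ for large $s$. So the conclusion of
Proposition~\ref{th:second} implies the hypothesis of
Proposition~\ref{th:hole} for the radii $s_0-1/\nu$.

\subsection{Choosing the radius.}
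\begin{other}\label{th:log}
If $u$ is transcendental and $u(R)=\bbC$, then $\theta-\omega$ descends for
some logarithmic form $\omega$.
\end{other}
\begin{proof}
We may assume that Proposition~\ref{th:hole} applies to no sequence. Fix
$K\geq\max(2C_0,k_0+2)$. We choose a sequence $s\to\infty$ and numbers
$\delta=\delta(s)$ in one of two ways.

(a) If $L(s)\leq s^{K+1}$ along some sequence, use that sequence and
$\delta=\delta_0$.

(b) Otherwise, for each large $s'$ let $\delta$ be the largest number in
$(0,\delta_0]$ with $L(s'-\delta)\leq(s'/\delta)^K$. Then $\delta<\delta_0$
and equality holds. Put $s=s'-\delta$. For large $s$,
\begin{equation}\label{eq:lower}
L(s-y)\geq\left(\frac s{\min(y+\delta,1)}\right)^K\quad\mbox{for }
0\leq y\leq s/2.
\end{equation}
This follows from the choice of $\delta$ when $y+\delta\leq\delta_0$, and
from $L(s-y)>(s/2)^{K+1}$ otherwise.

In both cases $Q\leq(s/\delta)^{K+2}$. Put $s_1=s-4\delta$. We claim that for
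large $s$ the set $u(R_{s-3\delta})$ contains the disk
$|w|\leq e^{L(s_1)}$. Suppose it omits a point $b$ of this disk. At a point
where $|u|$ is largest on $R_{s_1}$, Hadamard's convexity theorem gives
\[\frac{|du|}{|u-b|}\geq\frac{|du|}{2|u|}\geq\frac{L(s_1)-L(0)}{2s_1}.\]
After multiplication by $\delta^{k_0}$ this tends to infinity, in case (a)
because $u$ is transcendental and in case (b) by (\ref{eq:lower}). So if the
claim failed infinitely often, Proposition~\ref{th:hole} would apply.

The form $\phi$ of Proposition~\ref{th:first} therefore has a primitive
$\Phi$ near this disk. Put $z'=z-\Phi(u)$ and $\alpha=dz'=\theta-u^*\phi$.
The map $(u,z')$ is injective near $R_{s_1}$. We can fix $k\geq k_0$ so that
$|\alpha|\leq(s/\delta)^k$ on $R_{s_1}$. Let
\[Y=\max_{R_{s_1}}|\alpha|e^{-\sigma/2}(1-\sigma/s_1)^k.\]
If $Y$ is bounded along a subsequence, then a further subsequence of
$\alpha$ converges to a logarithmic form $\omega$ such that $\theta-\omega$
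descends, and we are done. We show that $Y\to\infty$ is impossible.

Use the notation of Lemma~\ref{th:window} for $\alpha$ on $R_{s_1}$. If $s_0$
were bounded along a subsequence, then $\alpha/Y$ would subconverge to a
non-zero logarithmic form that descends. Since $u(R)=\bbC$ this form would
be exact, and an exact logarithmic form is zero. So $s_0\to\infty$. Now
\[e^{s_0/2}(s_1/d)^k\leq|\alpha(x_0)|\leq(s/\delta)^k.\]
Hence $N\to\infty$ and $d/\delta\to\infty$. Since $d\leq3k$, this rules out
case (a). In case (b) we have $s_0-1/\nu\geq s-6d$, so with
$T=s_1/\min(d,1)$ the bound (\ref{eq:lower}) gives
\[L(s_0-1/\nu)\geq(T/7)^K\geq T^{C_0}.\]
By Proposition~\ref{th:second} and the remark after it,
Proposition~\ref{th:hole} applies. This is a contradiction.
\end{proof}

\section{The compact surface.}\label{sec:comp}
We now prove Theorem~\ref{th:str} together with the necessity of the
conditions in Theorem~\ref{th:class}. We may assume $P\neq\emptyset$. Note
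that a holomorphic map from a punctured disk to $E$ which omits a point
extends across the puncture. Indeed by Theorem~\ref{th:bloch} its
differential has size $O(1/\sigma)$. In particular, if $u$ is constant then
the injective map $z$ extends to $X$ and (A) holds. There are three other
cases.

\vspace{6pt}
{\em Case 1: $u$ is meromorphic on $X$, of degree $n\geq1$.} Let $\Gamma$ be
the normalisation of the closure of
$\{(x_1,x_2):x_1\neq x_2,\ u(x_1)=u(x_2)\}$ in $X\times X$. The map
$z(x_1)-z(x_2)$ is defined and non-zero off a finite subset of $\Gamma$, so
it extends to a holomorphic map $\Gamma\to E$. Summing over the fibres of the
first projection gives a holomorphic map $X\to E$ with differential
$n\theta-u^*\mathrm{Tr}_u\theta$. Call this differential $n\omega$. Then
$\theta-\omega$ descends, and (A) holds if $\omega\neq0$.

Suppose $\omega=0$, so that $\theta=u^*\phi$. Over the complement of a finite
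subset of $\bbC$ the map $u$ is a connected finite covering, and $z$
identifies each fibre with a subset of $E$. A loop acts on this subset as
translation by the corresponding period of $\phi$. So the monodromy group is
a finite subgroup of $E$ acting simply transitively, and (B) holds.
Furthermore $z$ is locally a function of $u$, so by injectivity $du$ has no
zero on $R$. If $P$ is one point then $du$ has a pole and no zero on $X$, and
$X$ has genus $0$.

\vspace{6pt}
{\em Case 2: $u$ is transcendental and $u(R)=\bbC$.} By
Theorem~\ref{th:log}, after subtracting an entire function of $u$ from $z$ we
may assume that $\theta=\omega$ is logarithmic. We show that it has no pole.

Suppose it has a pole at $p$, with residue $\gamma$. In a suitable coordinate
at $p$ we have $z=\gamma\log t$. Choose $\lambda\in\Lambda$ so that
$q=e^{\lambda/\gamma}$ satisfies $|q|<1$. The map $z$ has the same value at
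$t$, $qt$ and $q^2t$. So $H(t)=u(qt)-u(t)$ has no zero, and $H(qt)/H(t)$ omits
$0$ and $-1$. By Picard's theorem this ratio is meromorphic at $0$, and
iteration gives $\log|H|=O(\log^2|t|)$. Writing $H=t^me^f$ we conclude that
$f$ is holomorphic at $0$. So $H$ is meromorphic at $p$, and by comparing
Laurent coefficients so is $u$.

Now let $p'\in P$ be a point where $\omega$ is holomorphic. Then $z$ extends
across $p'$. There are holomorphic maps $y_1,y_2$ from a neighbourhood of $p'$
into the end at $p$, with disjoint images and $z\circ y_j=z$. The function
$(u-u\circ y_1)/(u\circ y_2-u\circ y_1)$ omits $0$ and $1$, so $u$ is
meromorphic at $p'$ too. Thus $u$ is meromorphic on $X$, a contradiction.

Hence $\omega$ is holomorphic on $X$. If $\omega\neq0$ then $z$ extends to a
non-constant map $X\to E$. If $\omega=0$ then $u$ is injective and $X$ has
genus $0$.

\vspace{6pt}
{\em Case 3: $u$ is transcendental and omits a value, say $0$.} The form
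$du/u$ is unbounded, since otherwise it would be logarithmic and $u$ would be
meromorphic. So Proposition~\ref{th:hole} applies with $b=0$ and proves
Theorem~\ref{th:str}. After subtracting from $z$ a holomorphic function of
$u\in\bbC^*$ we may assume
\[\theta=\gamma\frac{du}u+\omega,\qquad\gamma\in\bbC.\]
If $\omega=0$ then $R$ injects into a coset of the one-parameter subgroup
$\{(e^a,\gamma a)\}$. This subgroup is a copy of $\bbC$ or $\bbC^*$, so $X$ has
genus $0$.

Suppose $\omega\neq0$. Let $z_0$ be a primitive of $\omega$ on the universal
cover of $R$, and let $\Lambda'$ be the closure of $\Lambda+2\pi i\gamma\bbZ$.
The periods of $\omega$ lie in $\Lambda'$. Return to the proof of
Proposition~\ref{th:hole}. The sheets used there tend to $P$, so on them
$h(a)-\gamma a$ is within $o(1)$ of a constant. Thus (\ref{eq:miss}) says that
on compact sets
\[z_0-\beta_s-2\pi ij\gamma+o(1)\notin\Lambda\quad\mbox{for all }j\in J,\]
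where the $\beta_s$ are constants and the error is holomorphic. We may assume
$\beta_s\to\beta$ modulo $\Lambda$. The length of the interval $J$ tends to
infinity, so every point of $\Lambda'$ is a limit of points of
$\Lambda+2\pi i\gamma J$. By Hurwitz's theorem $z_0$ omits $\beta+\Lambda'$.

If $\Lambda'$ were not discrete it would contain a family of equally spaced
parallel lines, and $z_0$ would take values in a strip. The real part of a
non-zero multiple of $z_0$ would then be bounded. It would have no periods, so
it would be a harmonic function on $X$ and hence constant. This is impossible.
So $\Lambda'$ is a lattice containing $\Lambda$, and $z_0$ induces a
non-constant map $X\to\bbC/\Lambda'$. Multiplying by the index of $\Lambda$ in
$\Lambda'$ gives (A).

\vspace{6pt}
A surface of genus $0$ satisfies (B) with the trivial group. So
Theorem~\ref{th:str} is proved, as are both necessity statements in
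Theorem~\ref{th:class}.

\begin{proof}[Proof of sufficiency in Theorem~\ref{th:class}]
Given a non-constant $z:X\to E$, choose $u$ generating the function field of
$X$ over that of $E$. Then $(u,z)$ is birational onto its image, and so is
finite-valued and injective off a finite set.

Now let $u:X\to\bbP^1$ be as in (B), and identify its group with a subgroup of
$E$. Let $U\subset\bbC$ be the complement of the branch points. Choose
$\phi=\sum\gamma_j\,dw/(w-w_j)$ whose periods reduce modulo $\Lambda$ to the
monodromy homomorphism $H_1(U)\to E$. Then $z=\int u^*\phi$ is a well-defined
map $u^{-1}(U)\to E$ which separates the points of each fibre of $u$.
\end{proof}

\section{Further examples.}\label{sec:ex}
Every surface of genus two satisfies (B), and injects into $\bbC\times E$ once
its six Weierstrass points are removed. If its Jacobian is simple then removing
one point is never enough. Likewise a once-punctured torus can inject into
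$\bbC\times E$ only if it is isogenous to $E$. On the other hand the graph of
any holomorphic function on $E-P$ is injective, so Theorem~\ref{th:str} places
no bound on the growth of $u$.

For $R=\bbC$ we have $\omega=0$, and Theorem~\ref{th:str} classifies the
injective entire curves in $\bbC\times E$. After an affine change of parameter
they are the graphs $(t,\Phi(t))$ with $\Phi$ entire, and the spirals
\[(b+e^t,\ \gamma t+\Phi(e^t))\]
with $\Phi$ holomorphic on $\bbC^*$ and $2\pi i\gamma$ of infinite order in $E$.

It matters that $\bbC\times E$ is a product. Serre observed that
$\bbC^*\times\bbC^*$ is a holomorphic bundle of affine lines over $E$
\cite[Ch.~VI]{HarAmp}, and every compact Riemann surface injects into it after
removal of a suitable finite set. Rescaling the fibres of Serre's bundle gives
the comparison mentioned in the introduction.

\begin{prop}\label{th:bord}
A compact bordered Riemann surface has an injective holomorphic immersion into
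$\bbC\times E$ if and only if it has one into $\bbC^2$.
\end{prop}
\begin{proof}
Maps are understood to be holomorphic near the surface. Bounded subsets of
$\bbC^2$ embed in $\bbC\times E$. Conversely let $(u,z)$ be given, and take
$\Lambda=\bbZ+\tau\bbZ$. A lift $\tilde z$ has periods $m+n\tau$ for integral
cohomology classes $m$ and $n$. Choose a multivalued holomorphic function $f$
with periods $n$, and put $f_2=f+Mu$ and $f_1=\tilde z-\tau f_2$. Then
$F=(e^{2\pi if_1},e^{2\pi if_2})$ is single-valued, and it is an immersion for
large $M$.

Suppose that $F(x)=F(x')$ with $x\neq x'$ along a sequence $M\to\infty$. Take
lifts in a fixed compact set. The differences of $f_1$ and $f_2$ are integers,
and they are bounded because $\tilde z=f_1+\tau f_2$. So $z(x)=z(x')$ and
$u(x)-u(x')=O(1/M)$. By injectivity $x$ and $x'$ approach each other, and for
nearby lifts both integers vanish. Then $(u+f/M,\tilde z)$ identifies $x$ and
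$x'$. This is impossible, since these maps converge to an immersion.
\end{proof}

Thus the embedding problem for bordered surfaces is the same for the two
targets, whereas for punctured surfaces it is not. Our proof lets the radius
tend to infinity for one fixed map, and it gives no obstruction for bordered
surfaces. By Proposition~\ref{th:bord}, such an obstruction would answer
Forster's question in the negative.

\end{document}
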